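\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\renewcommand{\epsilon}{\varepsilon}

\title{The Caccetta--H\"aggkvist conjecture for triangle-free digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a digraph of order $n$ with minimum out-degree at least $d$ and with no directed cycle of length less than $g$, where $g\geq 3$. We show that if $D$ has no transitive triangle, then $n\geq gd$. The bound is sharp for all $g$ and $d$. It proves the Caccetta--H\"aggkvist conjecture for these digraphs at every girth, and it settles the transitive triangle case of a stronger conjecture of Grzesik, previously known for $g\leq 5$. We also show that for $g\geq 5$ equality holds only for the balanced blow-up of the directed cycle of length $g$.
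\end{abstract}

\section{Introduction}
All digraphs in this paper are finite and non-empty, and have no loops or parallel edges. The \textit{girth} of a digraph $D$ is the length of a shortest directed cycle, and $\delta^+(D)$ is its minimum out-degree. A \textit{transitive triangle} consists of three edges $uv$, $vz$, $uz$. A digraph of girth at least four has no transitive triangle exactly when its underlying graph is triangle-free.

Caccetta and H\"aggkvist \cite{CH} conjectured in 1978 that a digraph of order $n$ with girth at least $g$ and $\delta^+(D)\geq d$ satisfies $n\geq (g-1)d+1$. This is open already for $g=4$ (see \cite{HKN}). Chv\'atal and Szemer\'edi \cite{CS} proved it up to an additive error in the girth, and Shen \cite{Shen} reduced the error to $73$. The exact statement is known in some restricted classes, such as vertex-transitive digraphs \cite{Ham} and digraphs of small independence number \cite{Hompe}. For $g=4$, Razborov \cite{Raz} proved it for digraphs that avoid three given induced subdigraphs.

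Grzesik \cite{Grz} proposed to approach the conjecture by forbidding a transitive tournament. The bound he predicted is attained by iterated blow-ups of a directed cycle.

\begin{conj}[Grzesik]\label{conj-grz}
Let $g\geq 4$ and $k\geq 1$. If a digraph $D$ of order $n$ has girth at least $g$ and no transitive tournament on $2^k+1$ vertices, then $\delta^+(D)\leq (1/g+1/g^2+\dots+1/g^k)n$.
\end{conj}

He showed that Conjecture \ref{conj-grz} implies the Caccetta--H\"aggkvist conjecture, and proved it for $g=4$ and $k\leq 2$. One more case comes from work on edge-colored graphs. For such a graph $H$, let $\delta^c(H)$ be the least number of colors seen at a vertex, and call a cycle \textit{rainbow} if no color repeats on it.

\begin{theorem}[Ding et al.\ \cite{Ding}]\label{thm-ding}
Every edge-colored triangle-free graph $H$ of order $n$ with $\delta^c(H)\geq n/5+3\sqrt n$ contains a rainbow cycle of length four.
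\end{theorem}

Applied to large blow-ups of a digraph, with each edge colored by its head, Theorem \ref{thm-ding} gives Conjecture \ref{conj-grz} for $g=5$ and $k=1$. Czygrinow and Parvatikar \cite{CP} recently proved a stability version of this case and used it to replace $n/5+3\sqrt n$ by $(n+7)/5$ for large $n$. As far as we know, for $g\geq 6$ even the Caccetta--H\"aggkvist bound has not been established for triangle-free digraphs. We prove the case $k=1$ of Conjecture \ref{conj-grz} for every girth.

\begin{theorem}\label{thm-main}
Let $g\geq 3$ and $d\geq 1$ be integers. If $D$ is a digraph of order $n$ with no transitive triangle, girth at least $g$, and $\delta^+(D)\geq d$, then $n\geq gd$.
\end{theorem}

In other words, for $\ell\geq2$, a digraph with no transitive triangle and $\delta^+(D)>n/(\ell+1)$ has a directed cycle of length at most $\ell$. So the Caccetta--H\"aggkvist conjecture holds in this class with room to spare. The cases $k\geq 2$ of Conjecture \ref{conj-grz} are not addressed here.

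The proof grows out of the argument in \cite[Section 3.1]{CP}. There one fixes an edge $uv$, treats the vertices of $N^+(u)$ that are reached from $v$ separately, and finds a set whose out-going edges all end in a small set $C$. Two adjacent vertices have no common out-neighbor, so they have to share $C$, and together they keep many out-neighbors inside the set. The in-degrees are controlled by the Cauchy--Schwarz inequality. We use these ideas at every distance from $uv$.

Two further ingredients make this possible. The first is a weighted form of a theorem of Aharoni et al.\ \cite{ABCGZ}, which turns the degree condition inside the set into a short cycle. The second is a count of pairs of vertices, in which a pair is weighted by the difference of the two out-neighborhoods. Seymour and Spirkl \cite{SS} used a related count for bipartite digraphs with no cycle of length at most four, and they also passed from a small distance layer to an auxiliary digraph. Growing out-balls and then averaging is a standard approach to the conjecture (see \cite{Shen,SS}).

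The next example shows that Theorem \ref{thm-main} cannot be improved.

\begin{example}\label{ex-blowup}
Let $n\geq g\geq 3$. Split $n$ vertices into sets $V_1,\dots,V_g$ of size $\lfloor n/g\rfloor$ or $\lceil n/g\rceil$, and put all edges from $V_i$ to $V_{i+1}$, with indices modulo $g$. This digraph has girth $g$, no transitive triangle, and minimum out-degree $\lfloor n/g\rfloor$. When $n=gd$ we denote it by $C_g(d)$.

For $g=4$ there are other extremal digraphs. Join each $z\in\mathbb Z_{4d}$ to $z+1,z+3,\dots,z+2d-1$. The result is an orientation of a bipartite graph with all out-degrees $d$, and for $d\geq 2$ it is not $C_4(d)$, because no two vertices have the same out-neighborhood.
\end{example}

For larger girth the extremal digraph is unique.

\begin{theorem}\label{thm-unique}
If $g\geq 5$ and $n=gd$ in Theorem \ref{thm-main}, then $D$ is isomorphic to $C_g(d)$.
\end{theorem}

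We mention two consequences of Theorem \ref{thm-main}. Seymour and Spirkl \cite{SS} conjectured that a bipartite digraph with $n$ vertices in each part and all out-degrees greater than $n/(s+1)$ has girth at most $2s$, and proved this for $s\in\{1,2,3,4,6\}$ and $s\geq 224539$. Their statement is the special case of Theorem \ref{thm-main} in which $g=2s+2$ and $D$ is bipartite with equal parts. The second consequence extends Theorem \ref{thm-ding}, in asymptotic form, to longer cycles.

\begin{cor}\label{cor-rainbow}
For every $\ell\geq 4$ and $\epsilon>0$ there is $n_0$ such that every edge-colored triangle-free graph $H$ of order $n\geq n_0$ with $\delta^c(H)\geq (1/(\ell+1)+\epsilon)n$ has a rainbow cycle of length at most $\ell$.
\end{cor}

Coloring each edge of $C_{\ell+1}(d)$ by its head shows that the constant $1/(\ell+1)$ is optimal, since every rainbow cycle in this coloring is directed.

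Section \ref{sec-prelim} fixes notation, defines extremal digraphs, and reduces the problem to an inequality for a single edge. Section \ref{sec-nonext} proves this inequality in two parts: the first bounds the girth in terms of a set with small boundary, and the second applies the bound to sets grown from the edge. Section \ref{sec-ext} describes the extremal digraphs and completes the proofs of the results above.

\section{Preliminaries}\label{sec-prelim}
We write $N^+(z)$ and $N^-(z)$ for the out- and in-neighborhood of a vertex $z$. For a set $Y$ of vertices, let $N^+(Y):=\bigcup_{y\in Y}N^+(y)$ and $\partial Y:=N^+(Y)\setminus Y$. All walks and cycles in digraphs are directed. A closed walk of positive length $t$ contains a cycle of length at most $t$.

Deleting edges creates no cycle and no transitive triangle. Therefore, until the end of Section \ref{sec-structure}, we assume that $D=(V,E)$ has order $n$, girth at least $g\geq 3$, no transitive triangle, and \textit{all out-degrees equal to} $d\geq 1$. Then every out-neighborhood is an independent set, and
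\begin{equation}\label{eq-disjoint}
N^+(y)\cap N^+(y')=\emptyset\qquad\text{for every edge } yy'.
\end{equation}

\begin{defn}\label{def-ext}
An edge $uv$ is extremal if $N^+(N^+(u))\subseteq N^+(v)\cup N^-(v)$. The digraph $D$ is extremal if all of its edges are extremal.
\end{defn}

For $t\geq 1$, let $B_t(u)$ be the set of ends of walks from $u$ whose length is between $1$ and $t$. For an edge $uv$, let
\[m_t(uv):=|B_t(u)\setminus N^-(v)|.\]
Finally, set $p:=\lfloor (g-1)/2\rfloor$ and $q:=\lceil (g-1)/2\rceil$, so that $p+q=g-1$.

\begin{fact}\label{fact-count}
The average of $m_p(uv)+m_q(uv)$ over all edges $uv$ is at most $n-d$.
\end{fact}
\begin{proof}
For $u,z\in V$ let $\omega(u,z):=|N^+(u)\setminus N^+(z)|=d-|N^+(u)\cap N^+(z)|$. This function is non-negative and symmetric. The in-degrees sum to $nd$, so by the Cauchy--Schwarz inequality,
\[\sum_{u,z\in V}\omega(u,z)=n^2d-\sum_{v\in V}|N^-(v)|^2\leq nd(n-d).\]
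Counting the triples $(u,v,z)$ with $uv\in E$, $z\in B_t(u)$ and $zv\notin E$ gives
\[\sum_{u\in V}\sum_{z\in B_t(u)}\omega(u,z)=\sum_{uv\in E}m_t(uv).\]
No pair $(u,z)$ satisfies both $z\in B_p(u)$ and $u\in B_q(z)$, because $p+q<g$. Using the symmetry of $\omega$, we get
\[\sum_{uv\in E}\big(m_p(uv)+m_q(uv)\big)\leq\sum_{u,z\in V}\omega(u,z)\leq nd(n-d),\]
and $|E|=nd$.
\end{proof}

We will also need a variant of the following result.

\begin{theorem}[Aharoni et al.\ \cite{ABCGZ}]\label{thm-abcgz}
Every digraph $F$ with $\delta^+(F)\geq 1$ has girth at most $2\sum_{y\in V(F)}1/(|N_F^+(y)|+1)$.
\end{theorem}

\section{The Non-extremal Case}\label{sec-nonext}
We show in this section that every edge satisfies $m_p(uv)+m_q(uv)\geq (g-1)d$, and that for $g\geq 5$ the inequality is strict unless $uv$ is extremal. By Fact \ref{fact-count}, this gives $n\geq gd$, with strict inequality if $g\geq 5$ and $D$ is not extremal.

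\subsection{Part 1}
We first extend Theorem \ref{thm-abcgz} to digraphs in which each vertex costs one or two. The proof follows the deletion argument of \cite{ABCGZ}, but it sometimes has to delete two vertices at once.

\begin{lemma}\label{lem-weighted}
Let $F$ be a digraph with $\delta^+(F)\geq 1$, let $\kappa:V(F)\to\{1,2\}$, and let
\[\Phi(F):=\sum_{y\in V(F)}\frac{\kappa(y)}{|N^+_F(y)|+1}.\]
Then $F$ has a cycle $C$ with $\sum_{y\in V(C)}\kappa(y)\leq 2\Phi(F)$.
\end{lemma}
\begin{proof}
Let $F$ be a counterexample of least order. Write $k_y:=|N_F^+(y)|$ and $f(y):=\kappa(y)/(k_y+1)$. By minimality,
\begin{equation}\label{eq-minimal}
\Phi(F-Z)>\Phi(F)\quad\text{whenever }\emptyset\neq Z\subsetneq V(F)\text{ and }\delta^+(F-Z)\geq 1.
\end{equation}
A strong component with no edge leaving it keeps all its out-degrees, so $F$ is strongly connected by (\ref{eq-minimal}). Call $y$ \textit{branching} if $k_y\geq 2$. If no vertex is branching, then $F$ is a cycle of cost exactly $2\Phi(F)$. Thus $F$ has a branching vertex, and at least three vertices.

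Starting from any vertex and following the unique out-going edge while there is only one, we reach a branching vertex, since $F$ is strongly connected. Let $T_b$ be the set of vertices from which this process ends at $b$. The sets $T_b$ partition $V(F)$. Each $T_b$ is a tree directed towards its root $b$, in which the children of a vertex are all of its in-neighbors of out-degree one. A \textit{leaf} is a vertex with no children.

For $z\in V(F)$, let
\[I(z):=\sum_{y\in N_F^-(z),\ k_y\geq 2}\frac{\kappa(y)}{k_y(k_y+1)}.\]
Then $\sum_z I(z)$ is the sum of $f(b)$ over the branching vertices $b$. Hence we can fix a branching vertex $b$ with
\begin{equation}\label{eq-tree}
\sum_{z\in T_b}I(z)\leq f(b)\leq 2/3.
\end{equation}
If $z$ is a leaf, then $\delta^+(F-z)\geq 1$ and $\Phi(F-z)=\Phi(F)+I(z)-f(z)$, so $I(z)>f(z)$ by (\ref{eq-minimal}). By (\ref{eq-tree}), $b$ is not a leaf. So every leaf $z$ of $T_b$ has out-degree one, and $I(z)>1/2$. Using (\ref{eq-tree}) again, $T_b$ has exactly one leaf $w$, and $T_b$ is a path from $w$ to $b$.

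Let $w'$ be the out-neighbor of $w$. Then $I(w')<2/3-1/2=1/6$, so $w'$ has no in-neighbor of out-degree two. Also, $w$ is the only child of $w'$. It follows that $\delta^+(F-\{w,w'\})\geq 1$.

Consider the effect on $\Phi$ of deleting $w$ and $w'$. If a remaining vertex $y$ loses one out-neighbor, its term grows by $\kappa(y)/(k_y(k_y+1))$. If it loses two, then $k_y\geq 3$, and its term grows by
\[\frac{2\kappa(y)}{(k_y-1)(k_y+1)}\leq\frac{3\kappa(y)}{k_y(k_y+1)}.\]
The total growth is therefore at most $I(w)+2I(w')<2/3+1/6<1$. On the other hand, the deleted terms satisfy $f(w)\geq 1/2$ and $f(w')\geq 1/2$. Indeed, either $k_{w'}=1$, or $w'=b$ and $f(b)\geq I(w)>1/2$. Thus $\Phi$ decreases, contrary to (\ref{eq-minimal}).
\end{proof}

We now return to $D$, and combine Lemma \ref{lem-weighted} with the observation from \cite{CP} that adjacent vertices must share a small boundary.

\begin{lemma}\label{lem-cut}
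Let $0\leq x<1$, and let $Y\subseteq V$ be a non-empty set with $|\partial Y|\leq xd$. Then for every $Y_1\subseteq Y$,
\[\frac g2<\sum_{y\in Y_1}\frac{1}{|N^+(y)\cap Y|}+\frac{2|Y\setminus Y_1|}{(2-x)d}.\]
\end{lemma}
\begin{proof}
Since $x<1$, every $y\in Y$ has an out-neighbor $y'\in Y$. Define a digraph $F$ on $Y$ as follows.
\begin{itemize}
\item For $y\in Y_1$, let $\kappa(y):=1$ and $N_F^+(y):=N^+(y)\cap Y$.
\item For $y\in Y\setminus Y_1$, let $\kappa(y):=2$ and $N^+_F(y):=(N^+(y)\cup N^+(y'))\cap Y$.
\end{itemize}
As $g\geq 3$, $F$ has no loops. By (\ref{eq-disjoint}), the set $N^+(y)\cup N^+(y')$ has $2d$ elements, and at most $xd$ of them lie outside $Y$. So $|N_F^+(y)|\geq(2-x)d$ for $y\in Y\setminus Y_1$, and $\Phi(F)$ is strictly smaller than the right-hand side of the claimed inequality.

Each edge $yz$ of $F$ corresponds to a walk from $y$ to $z$ in $D$ of length at most $\kappa(y)$. The cycle given by Lemma \ref{lem-weighted} thus yields a closed walk in $D$ of positive length at most $2\Phi(F)$, and so $g\leq 2\Phi(F)$.
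\end{proof}

\subsection{Part 2}
Fix an edge $uv$ and let $S:=N^+(u)$. Then $S$ is an independent set of size $d$ that contains $v$. We measure the position of a vertex $z$ in two ways.
\begin{itemize}
\item Let $\rho(z)$ be the least length of a walk from a vertex of $S$ to $z$.
\item Let $h(z)$ be the least number of vertices outside $S$ on a walk from $v$ to $z$, counted with multiplicity and including $z$ if $z\notin S$.
\end{itemize}
Each value is infinite if there is no such walk. For $i,j\geq 0$, define
\[X(i,j):=\{z\in V:\rho(z)\leq i,\ h(z)\leq j\}\qquad\text{and}\qquad A(i,j):=X(i,j)\setminus S.\]
These sets increase with $i$ and $j$, and $v\in X(i,j)$.

\begin{fact}\label{fact-sets}
\begin{itemize}
\item[(a)] $N^+(X(i,j))\subseteq X(i+1,j+1)$ and $\partial X(i,j)\subseteq A(i+1,j+1)\setminus A(i,j)$.
\item[(b)] If $s\in S\cap X(i,j)$, then $N^+(s)\subseteq A(1,j+1)$.
\item[(c)] $A(0,j)=\emptyset$ and $A(1,1)=N^+(v)$.
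\item[(d)] If $2j\leq g-1$, then $S\cup A(i,j)\subseteq B_{i+1}(u)\setminus N^-(v)$.
\end{itemize}
\end{fact}
\begin{proof}
Along an edge $yz$, each of $\rho$ and $h$ grows by at most one. If $z\in S$, then $\rho(z)=0$ and $h(z)\leq h(y)$. This gives (a). Parts (b) and (c) follow from the definitions, since $S$ is independent.

For (d), note that $B_{i+1}(u)=\{z:\rho(z)\leq i\}$ and that $S\cap N^-(v)=\emptyset$. Let $z\in A(i,j)$, and take a walk from $v$ to $z$ with at most $j$ vertices outside $S$. Each vertex of $S$ on this walk is followed by a vertex outside $S$, so the walk has length at most $2j-1$. An edge $zv$ would give a closed walk of length at most $2j<g$.
\end{proof}

The next lemma is what Lemma \ref{lem-cut} says about the sets $X(i,j)$.

\begin{lemma}\label{lem-step}
Let $r\geq 2$ and $j\in\{r-1,r\}$, and suppose that $|A(r-2,r-2)|\geq (r-2)d$. Define $\sigma$, $x$ and $\tau$ by
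\[|A(r-1,j)|=(r-1+\sigma)d,\quad |A(r,j+1)\setminus A(r-1,j)|=xd,\quad |A(1,j+1)\setminus A(r-1,j)|=\tau d.\]
If $x<1$, then
\begin{equation}\label{eq-step}
\frac g2<r-2+\frac{2(1+\sigma)}{2-x}+\min\left\{\frac1{1-\tau},\frac{2}{2-x}\right\}.
\end{equation}
\end{lemma}
\begin{proof}
Note that $\tau\leq x<1$. Let $Y:=X(r-1,j)$, and choose $Q\subseteq A(r-2,r-2)$ with $|Q|=(r-2)d$. By Fact \ref{fact-sets}(a), $|\partial Y|\leq xd$, and every vertex of $Q$ has all $d$ of its out-neighbors in $Y$. By Fact \ref{fact-sets}(b), every vertex of $S\cap Y$ has at least $(1-\tau)d$ out-neighbors in $Y$. The set $Y$ is the disjoint union of $Q$, of $S\cap Y$, which has at most $d$ vertices, and of $(1+\sigma)d$ other vertices. Apply Lemma \ref{lem-cut} once with $Y_1=Q\cup(S\cap Y)$ and once with $Y_1=Q$.
\end{proof}

We begin with a growth estimate that stops slightly short of the radius we need.

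\begin{lemma}\label{lem-diagonal}
If $r\geq 0$ and $g\geq 2r+4$, then $|A(r,r)|\geq rd$.
\end{lemma}
\begin{proof}
We use induction on $r$. For $r\leq 1$ this is Fact \ref{fact-sets}(c). Let $r\geq 2$, suppose that $|A(r,r)|<rd$, and consider Lemma \ref{lem-step} with $j=r-1$. By induction its hypothesis holds and $\sigma\geq 0$. We have $\sigma+x<1$, so $x<1$ and $1+\sigma<2-x$. Now (\ref{eq-step}) gives $g/2<r+2/(2-x)<r+2$, a contradiction.
\end{proof}

For the last step we look at two of the sets $X(i,j)$ together. Let $r\geq 2$ and $g\geq 2r+2$. Lemma \ref{lem-diagonal} applies to $r-2$ and $r-1$. Consider the chain
\[A(r-1,r-1)\subseteq A(r-1,r)\subseteq A(r,r)\subseteq A(r,r+1).\]
Write $(r-1+\alpha_0)d$ for the size of the first set, and $\alpha_1d$, $\alpha_2d$, $\alpha_3d$ for the three successive increments. All $\alpha_i$ are non-negative. The parameters in Lemma \ref{lem-step} are then as follows:
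\begin{align}
&\text{for } j=r-1, &&\sigma=\alpha_0, && x=\alpha_1+\alpha_2, &&\tau\leq\alpha_1;\label{eq-first}\\
&\text{for } j=r, &&\sigma=\alpha_0+\alpha_1, && x=\alpha_2+\alpha_3, &&\tau\leq\alpha_3.\label{eq-second}
\end{align}
The bound on $\tau$ in (\ref{eq-first}) holds because $A(1,r)\subseteq A(r-1,r)$. The one in (\ref{eq-second}) holds because a vertex $z\in A(1,r+1)\setminus A(r-1,r)$ has $h(z)=r+1$, and so lies in $A(r,r+1)\setminus A(r,r)$.

The following two lemmas are designed for odd and even $g$, respectively.

\begin{lemma}\label{lem-odd}
If $r\geq 1$ and $g\geq 2r+3$, then $|A(r,r+1)|\geq rd$. If equality holds, then $A(i,i+1)=A(i,i)$ for every $i=1,\dots,r$.
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=1$ both statements follow from $|A(1,1)|=d$. Let $r\geq 2$, and suppose that $|A(r,r+1)|\leq rd$, that is,
\[\alpha_0+\alpha_1+\alpha_2+\alpha_3\leq 1.\]
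In both (\ref{eq-first}) and (\ref{eq-second}) we then have $\sigma+x\leq 1$, so $x\leq 1$ and $2(1+\sigma)/(2-x)\leq 2$. If $x<1$, then (\ref{eq-step}) and $g/2\geq r+3/2$ force both $1/(1-\tau)$ and $2/(2-x)$ to exceed $3/2$. Consequently, for each $j\in\{r-1,r\}$,
\begin{equation}\label{eq-dichotomy}
\text{either } x=1, \quad\text{or } \tau>1/3 \text{ and } x>2/3.
\end{equation}
We use (\ref{eq-dichotomy}) three times.
\begin{itemize}
\item For $j=r-1$, both alternatives give $\alpha_1+\alpha_2>2/3$. Hence $\alpha_3<1/3$.
\item For $j=r$, we now have $\tau<1/3$. Hence $\alpha_2+\alpha_3=1$ and $\alpha_0=\alpha_1=0$.
\item For $j=r-1$, we now have $\tau=0$. Hence $\alpha_2=1$ and $\alpha_3=0$.
\end{itemize}
Thus $|A(r,r+1)|=rd$ and $A(r,r+1)=A(r,r)$. Moreover $|A(r-1,r)|=(r-1)d$, so the equalities for $i<r$ follow by induction.
\end{proof}

\begin{lemma}\label{lem-even}
If $r\geq 1$ and $g\geq 2r+2$, then $|A(r-1,r)|+|A(r,r)|\geq (2r-1)d$. If equality holds, then $|A(r-1,r)|=(r-1)d$.
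\end{lemma}
\begin{proof}
For $r=1$ this is Fact \ref{fact-sets}(c). Let $r\geq 2$, take $j=r-1$, and write $a:=\alpha_1$. By (\ref{eq-first}),
\[|A(r-1,r)|+|A(r,r)|=(2r-2+2\sigma+a+x)d.\]
Suppose that $2\sigma+a+x\leq 1$. If $x=1$, then $\sigma=a=0$ and both conclusions hold. It remains to rule out $x<1$.

In that case $\tau\leq a\leq x<1$. We have $2-x\geq 1+a$ and $2(1+\sigma)\leq(2-x)+(1-a)$, and so
\[\frac{2(1+\sigma)}{2-x}\leq 1+\frac{1-a}{1+a}=\frac 2{1+a}.\]
Since $g/2\geq r+1$, inequality (\ref{eq-step}) gives
\[3<\frac2{1+a}+\min\left\{\frac1{1-a},\frac2{1+a}\right\}.\]
If $a\geq 1/3$, the right-hand side is at most $4/(1+a)\leq 3$. If $a\leq 1/3$, it is at most $(3-a)/(1-a^2)$, which is at most $3$ because $3a^2\leq a$. In both cases we have a contradiction.
\end{proof}

We can now prove the inequality announced at the start of this section.

\begin{lemma}\label{lem-edge}
Every edge $uv$ satisfies $m_p(uv)+m_q(uv)\geq (g-1)d$. If $g\geq 5$ and equality holds, then $uv$ is extremal.
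\end{lemma}
\begin{proof}
Since $2p\leq g-1$, Fact \ref{fact-sets}(d) shows that
\begin{equation}\label{eq-inclusion}
S\cup A(p-1,p)\subseteq B_p(u)\setminus N^-(v)\qquad\text{and}\qquad S\cup A(p,p)\subseteq B_{p+1}(u)\setminus N^-(v).
\end{equation}
Suppose first that $g$ is odd, so $g=2p+1$ and $q=p$. We have $|A(p-1,p)|\geq(p-1)d$, trivially if $p=1$ and by Lemma \ref{lem-odd} with $r=p-1$ otherwise. Hence $m_p(uv)+m_q(uv)\geq 2pd=(g-1)d$.

If $g$ is even, then $g=2p+2$ and $q=p+1$. Lemma \ref{lem-even} with $r=p$ gives
\[m_p(uv)+m_q(uv)\geq 2d+|A(p-1,p)|+|A(p,p)|\geq(2p+1)d=(g-1)d.\]

Now let $g\geq 5$, so that $p\geq 2$, and suppose that equality holds. For either parity of $g$, the first inclusion in (\ref{eq-inclusion}) is then an equality, and $|A(p-1,p)|=(p-1)d$. By Lemma \ref{lem-odd},
\begin{equation}\label{eq-collapse}
A(i,i+1)=A(i,i)\qquad\text{for } i=1,\dots,p-1.
\end{equation}
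Let $z\in N^+(S)\setminus N^-(v)$. Then $z\notin S$, $\rho(z)=1$, and $z\in B_p(u)\setminus N^-(v)$. So $z\in A(p-1,p)$, and $j:=h(z)$ satisfies $1\leq j\leq p$. If $j\geq 2$, then $z\in A(j-1,j)\setminus A(j-1,j-1)$, contrary to (\ref{eq-collapse}). Thus $z\in A(1,1)=N^+(v)$, and $uv$ is extremal.
\end{proof}

\begin{cor}\label{cor-nonext}
We have $n\geq gd$. If $g\geq 5$ and $D$ is not extremal, then $n>gd$.
\end{cor}
\begin{proof}
By Fact \ref{fact-count} and Lemma \ref{lem-edge}, $n-d\geq(g-1)d$. If $g\geq 5$ and some edge is not extremal, then this inequality is strict.
\end{proof}

\section{The Extremal Case}\label{sec-ext}
We first determine the extremal digraphs of order $gd$. We then deduce Theorems \ref{thm-main} and \ref{thm-unique} in Section \ref{sec-proofs}, and Corollary \ref{cor-rainbow} in Section \ref{sec-rainbow}.

\subsection{Structure of extremal digraphs}\label{sec-structure}
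\begin{lemma}\label{lem-twins}
If $g\geq 5$ and $D$ is extremal, then any two out-neighbors of a vertex have the same out-neighborhood.
\end{lemma}
\begin{proof}
Let $v,v'\in N^+(u)$, and suppose that $N^+(v)\neq N^+(v')$. These sets have the same size, so there are $z\in N^+(v)\setminus N^+(v')$ and $z'\in N^+(v')\setminus N^+(v)$. As $uv'$ is extremal, $zv'\in E$. As $uv$ is extremal, $z'v\in E$. Then $vzv'z'v$ is a closed walk of length four.
\end{proof}

\begin{lemma}\label{lem-structure}
If $g\geq 5$, $n=gd$, and $D$ is extremal, then $D$ is isomorphic to $C_g(d)$.
\end{lemma}
\begin{proof}
Fix a vertex $u$, and let $V_1:=N^+(u)$ and $V_{i+1}:=N^+(V_i)$ for $i\geq 1$. By Lemma \ref{lem-twins} and induction on $i$, every vertex of $V_i$ has out-neighborhood exactly $V_{i+1}$. In particular, $|V_i|=d$ for all $i$.

A vertex in $V_i\cap V_j$ with $i<j$ lies on a closed walk of length $j-i$. Hence $V_i\cap V_j=\emptyset$ whenever $0<j-i<g$. So $V_1,\dots,V_g$ partition $V$, and $V_{g+1}$ is disjoint from $V_2,\dots,V_g$. This forces $V_{g+1}=V_1$.
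\end{proof}

\subsection{Digraphs of girth at least $g$}\label{sec-proofs}
\noindent\textit{Proof of Theorem \ref{thm-main}.}
Keep exactly $d$ out-going edges at every vertex, and apply Corollary \ref{cor-nonext} to the resulting spanning subdigraph. $\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{thm-unique}.}
Let $D'$ be a spanning subdigraph of $D$ with all out-degrees equal to $d$. By Corollary \ref{cor-nonext}, $D'$ is extremal. By Lemma \ref{lem-structure}, it is a copy of $C_g(d)$, say with classes $V_1,\dots,V_g$.

Suppose that $D$ has a further edge $yz$ with $y\in V_i$ and $z\in V_j$, so $j\not\equiv i+1 \pmod g$. If $j=i$, then $y$, $z$ and a vertex of $V_{i+1}$ form a transitive triangle. Otherwise $D'$ has a path from $z$ to $y$ of length at most $g-2$, and $D$ has a cycle of length less than $g$. Thus $D=D'$. $\Box$

\subsection{Short rainbow cycles}\label{sec-rainbow}
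We use the associated digraph from \cite{CMNO,CP}, with random sampling in place of the regularity lemma.

\medskip
\noindent\textit{Proof of Corollary \ref{cor-rainbow}.}
Suppose that $H$ has no rainbow cycle of length at most $\ell$. For each vertex $y$ and each color at $y$, choose one edge $yz$ of that color and direct it from $y$ to $z$. Call the resulting digraph $D_H$. It has no transitive triangle, and $\delta^+(D_H)=\delta^c(H)$.

For $3\leq j\leq\ell$, the digraph $D_H$ has $O(n^{j-1})$ closed walks of length $j$. This is clear for walks that repeat a vertex. Any other such walk is a cycle of $H$, and so has two edges of the same color. The head of one of these two edges is not an end of the other. This head is determined by the remaining $j-1$ vertices, because the edges leaving a vertex of $D_H$ have distinct colors.

Let $G$ be the graph whose edges are the pairs joined in both directions in $D_H$, and let $\bar d$ be its average degree. The largest eigenvalue of $G$ is at least $\bar d$, so $G$ has at least $\bar d^{\,4}$ closed walks of length four. All of them are closed walks in $D_H$, so $\bar d=O(n^{3/4})$. Thus $D_H$ has $o(n^j)$ closed walks of length $j$ for every $2\leq j\leq\ell$.

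Choose vertices $z_1,\dots,z_M$ independently and uniformly at random, where $M$ is large in terms of $\ell$ and $\epsilon$ only. By Chernoff's inequality and a union bound, with probability at least $1/2$ every $i$ has more than $M/(\ell+1)$ indices $i'$ with $z_iz_{i'}\in E(D_H)$. With probability $1-o(1)$ as $n\to\infty$, the chosen vertices are distinct and span no cycle of length at most $\ell$ in $D_H$. For large $n$ both events can occur together. The digraph induced by $z_1,\dots,z_M$ then contradicts Theorem \ref{thm-main} with $g=\ell+1$. $\Box$

\end{document}
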